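\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theoremeight}{Theorem 8}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cJ}{\mathcal J}
\newcommand{\head}[1]{\bigskip\noindent{\bf #1}\medskip}

\begin{document}

\title{On the correlation of the Moebius function with rank-one systems at polynomial times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that bounded rank-one systems are disjoint from the Moebius function along every polynomial sequence of times, with a power saving. For Chacon's system, the staircase and similar constructions, we also obtain equidistribution of orbits along the values of a polynomial at the integers and at the primes.
\end{abstract}

\maketitle

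\head{(0). Introduction and Preliminaries}

Sarnak conjectured that the Moebius function is orthogonal to every sequence $f(T^nx)$ produced by a topological system of zero entropy. Bourgain \cite[Theorem 1]{B} proved this for rank-one systems whose cutting and spacer parameters are bounded. Later papers \cite{ALR}, \cite{Ry}, \cite{EG} admit wider classes of parameters. Here we strengthen the conclusion, and ask whether
\[
\frac1N\sum_{n\le N}\mu(n)f(T^{P(n)}x)\longrightarrow0 \tag{0.1}
\]
for every integer-valued polynomial $P$.

Eisner \cite{E} proposed (0.1) for minimal systems of zero entropy. It fails in that generality \cite{LS}, and we will see in \S3 that it even fails for some rank-one systems. For $\deg P\ge2$ it is not a case of Sarnak's conjecture, since passing to the squares can create entropy (cf.\ \cite{DMRS}). We know of no earlier proof of (0.1) even for Chacon's system and $P(n)=n^2$.

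Given integers $w_n\ge2$ and $a_{n,i}\ge0$, form the words
\[
B_0=0,\qquad B_{n+1}=B_n1^{a_{n,1}}B_n\cdots B_n1^{a_{n,w_n-1}}B_n. \tag{0.2}
\]
Put $h_n=|B_n|$ and $A_n=1+\max\{a_{j,i}:j\le n\}$. Let $X\subset\{0,1\}^{\Z}$ be the set of sequences all of whose finite subwords occur in some $B_n$, and let $T$ be the shift. The one-sided system of \cite{B} is a factor of $(X,T)$.

\begin{theorem}
Assume that
\[
\sup_n w_n<\infty,\qquad \log A_n=o(n). \tag{0.3}
\]
Let $P$ be an integer-valued polynomial of degree $d\ge1$. There is $\delta>0$, depending only on $d$ and $\sup w_n$, such that
\[
\sup_{x\in X}\Big|\sum_{n\le N}\mu(n)f(T^{P(n)}x)\Big|\ll N^{1-\delta} \tag{0.4}
\]
for every function $f$ of finitely many coordinates. In particular (0.1) holds for all $f\in C(X)$, uniformly in $x$.
\end{theorem}

Bourgain's theorem is (0.1) for $P(n)=n$ and bounded $A_n$. For $f=1$, (0.4) already implies a zero-free strip for $\zeta$, so some input of this kind is unavoidable. We use the recent theorem \cite[Theorem 1.1]{O} that no Dirichlet $L$-function vanishes in $\Re s>7/8$. It enters only through Lemma 7.

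We outline the proof. The zeros of $B_n$ lie close to a real arithmetic progression. This reduces the problem to sums of $\mu(n)g(\psi(n))e(\phi(n))$, where $e(\theta)=e^{2\pi i\theta}$, $\psi$ and $\phi$ are real polynomials, and $g$ is a product of functions of single digits in the mixed base $(w_j)$. In a constant base, such sums belong to Gelfond's problem on the digits of polynomial values. See \cite{MR}, \cite{DMRS}, \cite{DR} for squares, \cite{S2} for cubes and \cite{DMR} for large bases. We need a variable base, real coefficients and all degrees, and we prove the required estimate (Theorem 6) directly.

Following Spiegelhofer's treatment of linear $\psi$ in \cite{S1}, we remove the digits a few at a time by the Cauchy--Schwarz inequality. For each group of digits this requires a shift of $n$ that leaves the group unchanged. When $\deg\psi\ge2$, the mixed terms of the Taylor expansion seem to impose far too many conditions on these shifts. The main point (Lemma 2) is that the shifts can be chosen so that most of the conditions coincide. For this we adapt the construction by Haight \cite{H} and Ruzsa \cite{Ru} of sets with many differences and few $k$-fold sums.

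We now make the reduction, assuming only $w_n=o(\log h_n)$ and $\log A_n=o(n)$. A function of finitely many coordinates is a linear combination of $1$ and of shifts of products
\[
f(x)=\prod_{i\in I}1_{x_i=0},\qquad 0\in I\subset[0,\ell]. \tag{0.5}
\]
Fix such an $f$ and restrict $n$ to $(N,2N]$, with $N$ large. Let $m$ be least with $h_m>|P(2N)-P(N)|+\ell$, and put
\[
Q_j=w_0\cdots w_{j-1},\qquad Q=Q_m,\qquad W=\max_{j<m}w_j,\qquad\gamma=h_m/Q .
\]
Since $0\le h_{j+1}/Q_{j+1}-h_j/Q_j\le A_j/Q_j$, we have $1\le\gamma\ll1$ and $0\le\gamma Q_j-h_j\le2A_m$ for $j\le m$. Also
\[
Q=N^{d+o(1)},\qquad W=o(\log N). \tag{0.6}
\]
Number the letters of $B_m$, and its $Q$ zeros, starting from $0$. If $k=\sum_{j<m}k_jQ_j$ with $0\le k_j<w_j$, then the $k$-th zero is at the position
\[
Z(k)=\sum_{j<m}\big(k_jh_j+a_{j,1}+\dots+a_{j,k_j}\big)=\gamma k+O(mWA_m). \tag{0.7}
\]
Set $R=\lceil mWA_m\log N\rceil$. Let $F(t)=1$ if $B_m$ has a zero at $t+i$ for each $i\in I$, and $F(t)=0$ otherwise. Put $\chi(k)=F(Z(k))$.

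A subword of $x\in X$ of length at most $h_m$ occurs in $B_m1^aB_m$ for some $a\ge0$. Hence, after discarding $O(R)$ integers, $(N,2N]$ splits into at most three intervals. On one of them, $J_0$, the time $P(n)$ falls in the run $1^a$, and $f(T^{P(n)}x)=0$. On each of the others, say $J$, we have $f(T^{P(n)}x)=F(t)$, where $t=P(n)+b\in[2\gamma R,h_m-2\gamma R]$ and $b$ is a fixed integer. Put $\psi=(P+b)/\gamma$ and $k=\lfloor\psi(n)\rfloor$. By (0.7),
\[
F(t)=\sum_{|r|\le R}\chi(k+r)\int_{-1/2}^{1/2}e\big(\theta(Z(k+r)-t)\big)\,d\theta. \tag{0.8}
\]

The gap $Z(k+1)-Z(k)$, taken as $\infty$ for $k=Q-1$, depends only on the place and value of the lowest non-maximal digit of $k$. The value $\chi(k)$ is determined by $\ell$ consecutive gaps. So $\Z/Q\Z$ is partitioned into at most $(mW)^\ell$ cosets of subgroups, on each of which $\chi$ is constant. Therefore
\[
\chi(k)=\sum_{\xi\in Q^{-1}\Z/\Z}\hat\chi(\xi)e(\xi k),\qquad\sum_\xi|\hat\chi(\xi)|\le(mW)^\ell. \tag{0.9}
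\]

Call $g:\Z/Q\Z\to\mathbb C$ \emph{digital} if $g(k)=\prod_{j<m}g_j(k_j)$ with $|g_j|=1$. For real $y$ write $g(y)=g(\lfloor y\rfloor)$. The \emph{defect} of the $j$-th digit is
\[
\Delta_j=1-\Big|\frac1{w_j-1}\sum_{k=0}^{w_j-2}g_j(k+1)\overline{g_j(k)}\Big|.
\]
By (0.7), the function $g(k)=e(\theta Z(k)+\xi k)$ is digital, and its defects are
\[
\Delta_j=1-\Big|\frac1{w_j-1}\sum_{i=1}^{w_j-1}e(a_{j,i}\theta)\Big|. \tag{0.10}
\]
Thus (0.8) and (0.9) express $f(T^{P(n)}x)$ on $J$ as a superposition, of total mass $O(R(mW)^\ell)$, of sequences $g(\psi(n)+r)e(-\theta P(n))$ with $g$ digital.

The tools are collected in \S1. In \S2 we estimate these sequences and prove Theorem 1. The same estimate gives a prime number theorem, proved in \S3 without \cite{O}. Let $\nu$ be the invariant measure given by the limiting frequencies of words in $B_n$, and let $\|\theta\|$ denote the distance from $\theta$ to $\Z$.

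\begin{theoremeight}
Assume that $w_n=o(\log h_n)$, that $A_n=n^{O(1)}$, and that for some $c>0$ and $0\le\tau<1$
\[
\Big|\frac1{w_n-1}\sum_{i=1}^{w_n-1}e(a_{n,i}\theta)\Big|\le1-cn^{-\tau}\|\theta\|^2 \tag{0.11}
\]
for all $\theta$ and all large $n$. Let $P$ be a non-constant integer-valued polynomial and let $f\in C(X)$. Then (0.1) holds uniformly in $x$. Moreover
\[
\lim_N\frac1N\sum_{n\le N}f(T^{P(n)}x)=\lim_N\frac1N\sum_{n\le N}\Lambda(n)f(T^{P(n)}x)=\int f\,d\nu
\]
whenever the longest run of ones in $x_{-L}\cdots x_L$ has length $o(L)$. In particular this holds for every $x$ if the spacers are bounded.
\end{theoremeight}

This applies to Chacon's system $B_{n+1}=B_nB_n1B_n$, and to the classical staircase, which is mixing \cite{Ad}.

\head{(1). Shifts Adapted to the Digits}

In \S1 and \S2, $N$ is large and the base $w_0,\dots,w_{m-1}$ is arbitrary subject to (0.6). The letter $C$ denotes constants that depend only on the degrees involved.

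We use three classical facts. Let $\pi$ be a real polynomial of degree at most $k\ge1$, with coefficient $\beta$ at $n^k$. Let $J$ be an interval of at most $L$ integers, and let $0<\delta<1/2$.

\begin{itemize}
\item[(1.1)] If $|\sum_{n\in J}e(\pi(n))|\ge\delta L$, then $\|q\beta\|\le\delta^{-C}L^{-k}$ for some integer $1\le q\le\delta^{-C}$.
\item[(1.2)] If $L\ge\delta^{-C}$, $\vartheta\le\delta^C$, and $\|\pi(n)\|\le\vartheta$ for at least $\delta L$ elements of $J$, then $\|q\beta\|\le\vartheta\delta^{-C}L^{-k}$ for some integer $1\le q\le\delta^{-C}$.
\item[(1.3)] For every real $\beta$ there is an integer $1\le u\le\delta^{-C}$ with $\|\beta u^k\|\le\delta$.
\end{itemize}

See \cite[Proposition 4.3 and Lemma 4.5]{GT} for the first two, and \cite{Sc} for the third. After enlarging $C$, we may cut $\R/\Z$ into at most $\delta^{-C}$ equal arcs and let $u$ in (1.3) depend only on the arc containing $\beta$. To see this, apply (1.3) with $\delta/2$ at an endpoint of the arc.

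\begin{lemma}
Given $k\ge2$, $r\ge1$ and $\varepsilon>0$, there are $K$ and $0<\varepsilon'<\varepsilon$, depending only on $d,k,r,\varepsilon$, with the following property. Fix $j_*\le m$. There are a set $\cT$ of at most $K$ integers in $[1,N^\varepsilon]$, elements $t_1,\dots,t_m$ of $\cT$, and for each $(c_1,\dots,c_r)\in\R^r$ an integer $1\le u\le N^\varepsilon$, such that
\[
\Big\|\frac{c_l\,u^k\,t^{(1)}\cdots t^{(k)}}{Q_j}\Big\|\le N^{-\varepsilon'}\qquad(l\le r,\ \ t^{(1)},\dots,t^{(k)}\in\cT) \tag{1.4}
\]
whenever $t^{(1)}=t_j$ or $j=j_*$.

Moreover, $\R^r$ is partitioned into at most $N^\varepsilon$ pieces on which $u$ is constant. Each piece is defined by at most $K$ conditions of the form $\{\sigma c_l\}\in[a,b)$ with $\sigma\in\R$.
\end{lemma}

\begin{proof}
For $0\le x\le1$ let $Q(x)$ be the largest $Q_j\le Q^x$, and let $q(x)$ be the largest $k!$-th power dividing $Q(x)$. By (0.6), $\Pi=\prod_{p\le W}p^{k!}$ is $N^{o(1)}$. Hence
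\[
Q(x)\mid\Pi q(x),\qquad q(x)=Q^{x+o(1)},\qquad q(x)\mid q(x')\quad(x\le x').
\]

We will choose integers $K_1<K_2<\dots<K_{I+1}$, each dividing the next, with $K_1\ge4d/\varepsilon$. The \emph{cells of level $i$} are the intervals $(a/K_i,(a+1)/K_i]\subset(0,1]$. Write $(x_i^-,x_i^+]$ for the one containing $x$. The levels $2,\dots,I$ form $k$ consecutive \emph{rounds}. If a round starts just after level $i_0$, it consists of $kK_{i_0}$ levels. These are labelled by all the pairs $(\Gamma,p)$, where $\Gamma$ is a cell of level $i_0$ and $1\le p\le k$. Let $(\Gamma_i,p_i)$ be the label of level $i$, and define
\[
t(x)=\prod_{\substack{2\le i\le I\\ x\in\Gamma_i}}\Big(\frac{q(x_i^+)}{q(x_{i-1}^-)}\Big)^{1/p_i}. \tag{1.5}
\]
The $i$-th factor is an integer, is at most $Q^{1/K_{i-1}+o(1)}$, and depends only on the level $i$ cell of $x$. So the set $\cT$ of values of $t$ has at most $K_I$ elements, all at most $N^\varepsilon$. Put $t_j=t(\log Q_j/\log Q)$.

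Let $x=x^{(1)}=\log Q_j/\log Q$, and let $x^{(2)},\dots,x^{(k)}\in(0,1]$ be arbitrary. Say that a point \emph{leaves $x$} in a given round if it shares a cell with $x$ just before the round, but not at its last level. Each point leaves $x$ at most once, so there is a round in which none of our points does. In that round take the level $i$ for which $\Gamma_i\ni x$ and $p_i$ is the number of indices $l\le k$ with $x^{(l)}\in\Gamma_i$. These $p_i$ points lie in the level $i$ cell of $x$, and the other points have no $i$-th factor in (1.5). So the $i$-th factors of $t(x^{(1)}),\dots,t(x^{(k)})$ multiply to exactly $q(x_i^+)/q(x_{i-1}^-)$.

Let $T_<$ and $T_>$ be the products of their factors of levels less than and greater than $i$. Then
\[
\frac{t(x^{(1)})\cdots t(x^{(k)})}{Q_j}=\sigma b,\qquad\sigma=\frac{T_<}{\Pi q(x_{i-1}^-)},\qquad b=\frac{\Pi q(x_i^+)}{Q_j}\,T_>. \tag{1.6}
\]
Here $b$ is an integer, and $b\le Q^{(2k+1)/K_i+o(1)}\le Q^{3k/K_i}$. The number $\sigma$ depends only on the level $i-1$ cells of the $k$ points. It therefore lies in a set $\Sigma_i$ with $|\Sigma_i|\le K_{i-1}^k$. Let also $\Sigma_{I+1}$ be the set of all $t^{(1)}\cdots t^{(k)}/Q_{j_*}$, so that $|\Sigma_{I+1}|\le K_I^k$. We obtain (1.4), with $\varepsilon'=1/K_{I+1}$, provided that
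\[
\|\sigma c_lu^k\|\le Q^{-4k/K_i}\qquad(2\le i\le I+1,\ \ \sigma\in\Sigma_i,\ \ l\le r). \tag{1.7}
\]

List these conditions in order of increasing $i$ as $\|\beta_nu^k\|\le\delta_n$, $1\le n\le L$. Those of level $i$ have $n\le L_i:=riK_{i-1}^k$. Put $U_{L+1}=1$ and $U_n=(U_{n+1}^k/\delta_n)^CU_{n+1}$. Choose $u_1,u_2,\dots$ in turn, applying (1.3) with
\[
\beta=\beta_n(u_1\cdots u_{n-1})^k,\qquad\delta=\delta_nU_{n+1}^{-k}.
\]
Then $u_n\le U_n/U_{n+1}$, so $u=u_1\cdots u_L$ is at most $U_1$ and satisfies (1.7). The successive arcs used in (1.3) define a partition of the required form, with at most $U_1$ pieces. Finally
\[
\frac{\log U_1}{\log Q}\le\sum_{i=2}^{I+1}\frac{4kL_i(Ck+1)^{L_i}}{K_i}.
\]
The $i$-th numerator does not involve $K_i,K_{i+1},\dots$. We may thus choose the $K_i$ successively so that the $i$-th term is at most $2^{-i}\varepsilon/d$. Then $U_1\le N^\varepsilon$, and we take $K=L_{I+1}$.
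\end{proof}

The cancellation will come from a box norm estimate. It plays the role of Konieczny's Gowers norm bound \cite{Ko} in \cite{S1}, and holds in any base, without (0.6).

\begin{lemma}
Let $g$ be digital, $m'\le m$ and $r\ge2$. There is a probability measure on the integers of $[0,Q_{m'})$ with the following property. Let $z_1,\dots,z_r$ be independent samples from it, and let $k$ be uniform modulo $Q_m$. Suppose that $|\Phi_i(k,z_1,\dots,z_r)|\le1$ and that $\Phi_i$ does not depend on $z_i$. Then, with $c_r>0$,
\[
\E_k\Big|\E_z\,g(k+z_1+\dots+z_r)\prod_{i\le r}\Phi_i\Big|\ll_r\exp\Big(-c_r\sum_{j<m'}\Delta_j\Big). \tag{1.8}
\]
\end{lemma}

\begin{proof}
Fix $L=L(r)$ with $2^L\ge4r$. Choose a set $\cJ\subset[L,m')$ of indices at least $L+1$ apart, such that $\sum_{\cJ}\Delta_j\ge(\sum_{j<m'}\Delta_j-L)/(L+1)$. Put $R_j=Q_j/Q_{j-L}$ and $b_j=\lfloor R_j/r\rfloor$. Our measure is the law of $\sum_{j\in\cJ}\xi_jb_jQ_{j-L}$, where the $\xi_j$ are independent fair bits.

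By $r$ applications of the Cauchy--Schwarz inequality, the $2^r$-th power of the left side of (1.8) is at most
\[
\E\prod_{\omega\in\{0,1\}^r}g\big(k+z_1^{\omega_1}+\dots+z_r^{\omega_r}\big)^{(-1)^{|\omega|}}, \tag{1.9}
\]
where all $z_i^0,z_i^1$ are independent samples. For $j\in\cJ$ let $\Omega_j$ be the event that
\begin{itemize}
\item the bit $\xi_j$ is $0$ in every $z_i^0$ and $1$ in every $z_i^1$,
\item $\lfloor k/Q_{j-L}\rfloor\bmod R_j$ lies in $[R_j-rb_j,\ R_j-(r-1)b_j-2]$,
\item $k_j\ne w_j-1$.
\end{itemize}
These events are independent, and each has probability at least $4^{-r}/(4r)$.

In each sum in (1.9), the terms of the $z$'s with index below $j$ total less than $Q_{j-L}$. So the carry into the place $j-L$ is $0$ or $1$. On $\Omega_j$ it follows that the $j$-th digit of the sum is $k_j+1$ for $\omega=(1,\dots,1)$ and $k_j$ for all other $\omega$, and that no carry leaves this place. Hence $k_j$ enters the product only through the factor $(g_j(k_j+1)\overline{g_j(k_j)})^{\pm1}$.

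Condition on which of the $\Omega_j$ occur, and average first over the corresponding digits $k_j$. This bounds (1.9) by $\prod_{j\in\cJ}(1-\mathbb P(\Omega_j)\Delta_j)$, which gives (1.8).
\end{proof}

Next we record a quantitative form of Kronecker's theorem.

\begin{lemma}
Let $0<\tau,\vartheta<1/2$. Suppose that $\|a\beta_1+b\beta_2\|\ge\vartheta$ for all integers $a\ne0$ and $b$ with $|a|,|b|\le\tau^{-3}$. Then for every $\zeta$ there is an integer $|t|\le1/(\tau\vartheta)$ with $\|t\beta_1-\zeta\|\le\tau$ and $\|t\beta_2\|\le\tau$.
\end{lemma}

\begin{proof}
The function $\varphi(x)=\max(0,1-\|x\|/\tau)$ has $\hat\varphi\ge0$, $\hat\varphi(0)=\tau$, $\sum\hat\varphi=1$ and $\sum_{|a|>\tau^{-3}}\hat\varphi(a)\le\tau^2/4$. Give $t$ the Fej\'er distribution of order $\lceil1/(\tau\vartheta)\rceil$. Then $\E e(tx)$ is nonnegative, and it is at most $\tau^2/4$ if $\|x\|\ge\vartheta$. Consider
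\[
\E\,\varphi(t\beta_1-\zeta)\varphi(t\beta_2)=\sum_{a,b}\hat\varphi(a)\hat\varphi(b)e(-a\zeta)\,\E e\big(t(a\beta_1+b\beta_2)\big).
\]
The terms with $a=0$ contribute at least $\tau^2$, and the others at most $3\tau^2/4$ in absolute value. So the expectation is positive.
\end{proof}

The last lemma removes integer parts without any error term.

\begin{lemma}
Let $\pi$ be a real polynomial of degree at most $k$, let $\xi\in\R$ and $L>k+1$. On $1\le n\le L$, the sequence $e(\xi\lfloor\pi(n)\rfloor)$ is a linear combination of polynomial phases of degree at most $k$, with coefficients of total modulus $O_k(\log L)$. The same holds, with $O_k(\log^2L)$, for the indicator of $\{\pi(n)\}\in[a,b)$.
\end{lemma}

\begin{proof}
Consider the compact polytope of pairs $(\pi_1,y)$ with $\deg\pi_1\le k$, $y\ge0$ and
\[
\lfloor\pi(n)\rfloor\le\pi_1(n)\le\lfloor\pi(n)\rfloor+1-y\qquad(1\le n\le L).
\]
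The maximum of $y$ is positive and is attained at a vertex. There $\lfloor\pi_1(n)\rfloor=\lfloor\pi(n)\rfloor$, and by Cramer's rule the coefficients of $\pi_1$ have a common denominator $q\le L^C$. Write $e(\xi\lfloor\pi_1\rfloor)=e(\xi\pi_1)e(-\xi\{\pi_1\})$ and expand $e(-\xi\{x\})$ in characters of $q^{-1}\Z/\Z$. The coefficients are geometric sums, of total modulus $O(\log2q)$.

For the last assertion, the indicator equals $\frac12-\frac12e(\frac12\lfloor\pi-a\rfloor)e(\frac12\lfloor\pi-b\rfloor)$.
\end{proof}

\head{(2). Digital Functions along Polynomials}

\begin{theorem}
Let $d\ge1$ and $0<\eta\le1$. There is $c=c(d,\eta)>0$ with the following property. Assume (0.6), let $0<\rho\le1$, and let $g$ be a digital function with
\[
\prod_{j:\ \Delta_j\ge\rho\log w_j}w_j\ \ge\ N^\eta. \tag{2.1}
\]
Let $\psi,\phi$ be real polynomials of degree at most $d$, where the coefficient $\alpha$ of $n^d$ in $\psi$ satisfies $|\alpha|\asymp1$. Then, for $v=1$, $\mu$ or $\Lambda$ and every interval $J\subset(N,2N]$,
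\[
\sum_{n\in J}v(n)g(\psi(n))e(\phi(n))\ll N^{1-c\rho}(\log N)^C.
\]
The bound is uniform in $g$, $\rho$, $\phi$ and the lower coefficients of $\psi$.
\end{theorem}

\begin{proof}
Put $G(n)=g(\psi(n))e(\phi(n))$. Let $M\le2N^{1/2}$ be a power of $2$, let $N_1=N/M$, and let $l_1,l_2$ be independent and uniform among the integers of $[M,2M)$. We will show that
\[
\begin{aligned}
\E_{l_1}\Big|\sum_{l_1n\in J}G(l_1n)\Big|&\ll N_1N^{-c\rho},\\
\E_{l_1,l_2}\Big|\sum_{l_1n,\,l_2n\in J}G(l_1n)\overline{G(l_2n)}\Big|&\ll N_1N^{-c\rho}\qquad(M\ge N^{1/4}/2).
\end{aligned} \tag{2.2}
\]
For $v=1$ the theorem is the case $M=1$. For $v=\mu,\Lambda$ it follows from (2.2), with a smaller $c$, by Vaughan's identity with both parameters $N^{1/4}$ \cite[\S13.4]{IK}, partial summation and the Cauchy--Schwarz inequality.

We treat the second sum. For the first, omit all that refers to $l_2$. Put $\psi_\iota(n)=\psi(l_\iota n)$ for $\iota=1,2$. The inner sum is $\sum_{n\in J'}H(n)$, where $J'\subset[1,2N_1]$ is an interval and
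\[
H(n)=g(\psi_1(n))\overline{g(\psi_2(n))}e(\phi_0(n)),\qquad\deg\phi_0\le d.
\]

\medskip\noindent{\bf (a). Lowering the degree.}
Let $\varepsilon_d>0$ be small in terms of $d$ and $\eta$. We define exponents $\varepsilon_d>\dots>\varepsilon_1>0$ depending only on $d$ and $\eta$, and put $Y_k=\lfloor N^{\varepsilon_k}\rfloor$. An index $j_*$ will be fixed in (b), and the exponents do not depend on it.

For $k=d,\dots,1$ we construct a random integer $n_k$, an indexed family $\cS_k$ of boundedly many positive integers, and members $s_{k,j}$ of $\cS_k$ for $1\le j\le m$. They will satisfy
\[
\Big\|\frac{\psi_\iota^{(i)}(n_k)}{i!}\,\frac{s^{(1)}\cdots s^{(i)}}{Q_j}\Big\|\le Y_k^{-2d}\qquad(k<i\le d,\ \ s^{(1)},\dots,s^{(i)}\in\cS_k) \tag{2.3}
\]
for $\iota=1,2$, whenever $s^{(1)}=s_{k,j}$ or $j=j_*$.

Take $n_d$ uniform in $[1,2N_1]$ and, independently, $s_0$ uniform in $[1,N_1Y_d^{-2}]$. Put $\cS_d=\{s_0\}$ and $s_{d,j}=s_0$. For $k=d$, (2.3) is vacuous. Given $n_k$ and $\cS_k$ with $k\ge1$, set
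\[
n_{k-1}=n_k+\sum_{s\in\cS_k}y_ss, \tag{2.4}
\]
with new independent integers $y_s$, uniform in $[1,Y_k]$. If $k\ge2$, apply Lemma 2 with $\varepsilon=\varepsilon_k/8$ to the $2|\cS_k|^k$ numbers
\[
\frac{\psi_\iota^{(k)}(n_k)}{k!}\,s^{(1)}\cdots s^{(k)}\qquad(s^{(1)},\dots,s^{(k)}\in\cS_k). \tag{2.5}
\]
With the resulting $\cT$, $t_j$, $u$ and $\varepsilon'$, put
\[
\cS_{k-1}=(ust)_{s\in\cS_k,\,t\in\cT},\qquad s_{k-1,j}=us_{k,j}t_j,\qquad\varepsilon_{k-1}=\varepsilon'/(4d).
\]
To verify (2.3) for $k-1$, let $i\ge k$ and substitute
\[
\frac{\psi_\iota^{(i)}(n_{k-1})}{i!}=\sum_{i'\ge i}\binom{i'}i\frac{\psi_\iota^{(i')}(n_k)}{i'!}\Big(\sum_sy_ss\Big)^{i'-i}.
\]
The term with $i'=i=k$ contributes at most $N^{-\varepsilon'}$, by (1.4). The other terms give an integer combination of the quantities in (2.3) for $k$. Its coefficients have total size $O(Y_k^d)$, because $y_s\le Y_k$ and $ut\le Y_k$. Since $N^{-\varepsilon'}+O(Y_k^{-d})\le Y_{k-1}^{-2d}$, the induction goes through.

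The average of $H$ hardly changes in this process. The step from $n_d$ to $n_{d-1}$ is a translation by at most $N_1/Y_d$, independent of $n_d$. For $k\ge2$, the family $\cS_{k-1}$ does not depend on the vector $(y_s)$ in (2.4). Passing from $n_{k-1}$ to $n_{k-2}$ therefore translates this vector by an independent vector of size $O(Y_k^{1/2})$. Hence $\E\,1_{J'}(n_d)H(n_d)=\E\,1_{J'}(n_d)H(n_0)+O(Y_1^{-1/2})$. With $Y=Y_1$, this gives
\[
\frac1{N_1}\Big|\sum_{n\in J'}H(n)\Big|\ll\E\Big|\E_{y\in[1,Y]^{\cS_1}}H(n(y))\Big|+Y^{-1/2},\qquad n(y)=n_1+\sum_{s\in\cS_1}y_ss. \tag{2.6}
\]

\medskip\noindent{\bf (b). Choice of a window.}
Put $D=Y^{1/600}$ and $V=N^{\eta/100}$. As $\varepsilon_d$ is small, $D^{1000}\le V$. Among the $Q_j$ choose a chain $1=E_0\mid E_1\mid\cdots$, ending at $Q$, whose ratios $D_i=E_i/E_{i-1}$ lie in $[D,D^2]$, except that the last one may be smaller. The digits with $E_{i-1}\le Q_j<E_i$ form the $i$-th \emph{segment}. The \emph{window} will consist of two segments $i_*-1$ and $i_*$. Write
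\[
E_*=E_{i_*}=Q_{j_*},\qquad D_*=E_*/E_{i_*-2}\le D^4,\qquad E_+=E_{i_*+30}.
\]
We require $V^{10}\le E_*\le N^dV^{-10}$. We also require
\[
\|q\xi\|>VN^{-d}\qquad(1\le q\le V) \tag{2.7}
\]
for all $\xi$ of the following two kinds, where $a$ and $b$ are integers:
\[
\begin{aligned}
\xi&=\alpha a/E_+&&(0<|a|\le D^{393}),\\
\xi&=\alpha(a/E_*+b/E_i)&&(0<|a|\le D^{27},\ |b|\le D^{27},\ |i-i_*|>30).
\end{aligned}
\]
For the second kind, $|a+bE_*/E_i|\ge1/2$. So in all cases $|\xi|\ge V^9N^{-d}$. Unless $b\ne0$ and $E_i<V^3$, we also have $|\xi|\le V^{-2}$, and (2.7) follows.

In the remaining case, suppose that (2.7) fails. Multiplying by $E_i$ gives
\[
\|qb\alpha+qa\alpha E_i/E_*\|\le V^4N^{-d}\le V^{-6}/E_* .
\]
So there is a fraction $\alpha_0$, with denominator at most $V^2$, such that $V^{-3}\le E_*|\alpha-\alpha_0|\le V^5$. In particular $|\alpha-\alpha_0|\le V^{-5}$, and at most one fraction with such a denominator is this close to $\alpha$. Thus (2.7) holds as soon as $E_*$ avoids one interval of the form $[E,V^8E]$.

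The segments that cannot serve as segment $i_*-1$ therefore satisfy $\sum\log D_i\le\frac\eta2\log N$. There are at most $2d\log N/\log D$ segments in all. By (2.1), we can choose $i_*$ subject to our requirements so that
\[
\sum_{j\text{ in segment }i_*-1}\Delta_j\ \ge\ \frac{\rho\eta}{4d}\log D. \tag{2.8}
\]

\medskip\noindent{\bf (c). The linear coefficients are generic.}
We claim that, outside an event of probability $O(D^{-7})$, with $l_1,l_2$ also regarded as random, every $s\in\cS_1$ satisfies
\begin{align*}
\Big\|\frac{as\psi_1'(n_1)}{E_+}\Big\|&\ge D^{-400}&&(0<|a|\le D^{393}), \tag{2.9}\\
\Big\|\frac{as\psi_1'(n_1)}{E_*}+\frac{bs\psi_\iota'(n_1)}{E_i}\Big\|&\ge D^{-400}&&(0<|a|\le D^{27},\ |b|\le D^{27}). \tag{2.10}
\end{align*}
In (2.10), $(i,\iota)$ is any pair with $\iota=2$ or $|i-i_*|>30$.

There are $O(D^{393})$ conditions, so it suffices to show that each fails with probability $O(D^{-400})$. Let $\Theta$ be the quantity inside the norm. Majorizing the indicator of an arc by a Fej\'er kernel, we only need
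\[
\E\,e(p\Theta)\ll Y_d^{-1}\qquad(p\in\Z,\ 1\le p\le D^{400}). \tag{2.11}
\]

Let $d\ge2$. Fix $l_1,l_2,s_0$ and all the variables $y_s$, and vary $n=n_d$. We go through the steps $k=d,\dots,2$. Once the earlier multipliers $u$ are fixed, the numbers (2.5) are polynomials in $n$ of degree at most $d-2$. By the last part of Lemma 2, the range of $n$ thus splits into at most $Y_d$ pieces on which all the multipliers are constant. Each piece is defined by $O(1)$ conditions $\{\pi(n)\}\in[a',b')$ with $\deg\pi\le d-2$.

On a piece, $n_1-n$ is constant, and $s=q_0s_0$ with a constant integer $1\le q_0\le Y_d$. So $\Theta$ is there a polynomial in $n$ of degree at most $d-1$. Its coefficient at $n^{d-1}$ is
\[
dq_0s_0(\xi l_1^d+\xi_0),
\]
where $\xi$ satisfies (2.7). Here $\xi_0=b\alpha l_2^d/E_i$ if $\iota=2$, and $\xi_0=0$ otherwise. Expand the indicator of each piece by Lemma 5. This does not affect the coefficient at $n^{d-1}$. We obtain
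\[
|\E\,e(p\Theta)|\ll Y_d(\log N)^{O(1)}\sum_{1\le q\le dY_d^2}\E_{l_1,l_2,s_0}\sup_{\deg\pi\le d-2}\big|\E_ne\big(qs_0(\xi l_1^d+\xi_0)n^{d-1}+\pi(n)\big)\big| .
\]

Suppose that a term of this sum exceeds $Y_d^{-5}$, and fix a value of $l_2$ for which it does. Apply (1.1) in $n$ and then (1.2) in $s_0$, each time making the denominator common by the pigeonhole principle. We find $1\le q_1\le Y_d^C$ such that
\[
\|q_1(\xi l_1^d+\xi_0)\|\le Y_d^CN_1^{-d}\quad\text{for at least }Y_d^{-C}M\text{ values of }l_1. \tag{2.12}
\]
If $M$ exceeds a suitable power of $Y_d$, apply (1.2) in $l_1$. If not, we are dealing with the first sum in (2.2), so $\xi_0=0$ and we absorb $l_1^d$ into $q_1$. Either way, $\|q_2\xi\|\le Y_d^CN^{-d}$ for some $1\le q_2\le Y_d^C$. As $C$ depends only on $d$, this contradicts (2.7) for small $\varepsilon_d$. Hence (2.11) holds.

For $d=1$ we simply have $\Theta=s_0(\xi l_1+\xi_0)$. If $|\E\,e(p\Theta)|>Y_d^{-1}$, then (1.1) in $s_0$ gives (2.12), and we conclude as before.

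\medskip\noindent{\bf (d). Removing the other digits.}
Fix $l_1,l_2,n_1$ and $\cS_1$ satisfying (2.9) and (2.10). The window contributes to $g(\psi_1(n(y)))$ the factor $g_*(k_*(y))$, where $g_*$ is digital modulo $D_*$ and
\[
k_*(y)=\lfloor\psi_1(n(y))/E_{i_*-2}\rfloor\bmod D_* .
\]
The rest of $H(n(y))$ consists of the phase $e(\phi_0(n(y)))$ and of factors $\Phi_1,\dots,\Phi_r$, one for each remaining pair $(i,\iota)$. Here $d<r\ll1$. The factor $\Phi$ attached to $(i,\iota)$ is a function of
\[
k_\Phi(y)=\lfloor\psi_\iota(n(y))/E_{i-1}\rfloor\bmod D_i .
\]
For this factor write $E_i=Q_j$, and put
\[
s=s_{1,j},\qquad\beta_*=s\psi_1'(n_1)/E_*,\qquad\beta=s\psi_\iota'(n_1)/E_i .
\]
There is an integer $0<|t|\le D^{531}$ with
\[
\|t\beta_*-1/D_*\|\le D^{-9},\qquad D_i\|t\beta\|\le2/D_*. \tag{2.13}
\]
If $\iota=2$ or $|i-i_*|>30$, this follows from (2.10) and Lemma 4 with $\tau=D^{-9}$. Otherwise use (2.9) and Lemma 4 with $\beta_2=0$ and $\tau=D^{-131}$. Since $E_+/E_{i_*-31}\le D^{122}$, we get
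\[
ts\psi_1'(n_1)\equiv E_{i_*-2}+\vartheta\pmod{E_+},\qquad|\vartheta|\le D^{-9}E_{i_*-31}.
\]
This gives the first part of (2.13). It also gives $D_i\|t\beta\|\le|\vartheta|/E_{i-1}\le D^{-9}$ for $i\le i_*-2$, and $D_i\|t\beta\|\le2E_{i_*-2}/E_{i-1}\le2/D_*$ for $i>i_*$.

Let $\mathbf e\in\Z^{\cS_1}$ have the entry $t$ in the coordinate $s$, and zeros elsewhere. Let $y$ be uniform in $[1,Y]^{\cS_1}$, or in a translate of this box by a vector of size at most $Y$. We claim that
\[
\mathbb P\big(k_*(y+\mathbf e)\ne k_*(y)+1\big)\ll D^{-5},\qquad\mathbb P\big(k_\Phi(y+\mathbf e)\ne k_\Phi(y)\big)\ll D_*^{-1}. \tag{2.14}
\]
Indeed, expand $\psi_1(n(y))/E_*$ and $\psi_\iota(n(y))/E_i$ as polynomials in $y$. By (2.3), each nonlinear monomial containing $y_s$ has a coefficient within $O(Y^{-2d})$ of an integer. By (2.13), along a line $y+p\mathbf e$, $p\in\Z$, we therefore have
\[
k_*\equiv p+\lfloor\pi_*(p)\rfloor\pmod{D_*},\qquad k_\Phi\equiv\lfloor\pi(p)\rfloor\pmod{D_i}.
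\]
Here $\pi_*$ and $\pi$ are real polynomials of degree at most $d$, with $|\pi_*'|\ll D^{-5}$ and $|\pi'|\ll D_*^{-1}$ while the line is in the box. Such a polynomial crosses each integer level $O(1)$ times. Each line that meets the box has $\gg Y/|t|\ge D^{69}$ points in it. This proves (2.14).

Let $\mathbf e_1,\dots,\mathbf e_r$ be the vectors so attached to $\Phi_1,\dots,\Phi_r$. Apply Lemma 3 to $g_*$, with $m'$ the number of digits in segment $i_*-1$. It provides random integers $0\le z_1,\dots,z_r<D_{i_*-1}\le D_*/D$. Take also $z_0$ uniform in $[0,D_*)$, and put
\[
y'=y+z_0\mathbf e_1+z_1\mathbf e_1+\dots+z_r\mathbf e_r.
\]
This is a translation by $O(D^{535})$, so $\E_yH(n(y))=\E_{y,z}H(n(y'))+O(1/D)$. Now apply (2.14) one step at a time. Outside an event of probability $O(1/D)$,
\[
k_*(y')=k_*(y)+z_0+z_1+\dots+z_r,\qquad\Phi_a(y')=\Phi_a(y'-z_a\mathbf e_a)\quad(1\le a\le r).
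\]
The last expression does not depend on $z_a$. Since $r>d$, every monomial of $\phi_0(n(y'))$ omits one of $z_1,\dots,z_r$, so the phase also splits into factors of this type. For fixed $y$, the residue $k_*(y)+z_0$ is uniform modulo $D_*$. Lemma 3 and (2.8) now give
\[
\E_yH(n(y))\ll D^{-1}+D^{-c_r\rho\eta/(4d)}.
\]
Together with (2.6) and (c), this proves (2.2).
\end{proof}

When (2.1) fails, we expand $g$ in characters and use the following standard consequence of a zero-free half-plane.

\begin{lemma}
For each $d\ge1$ there is $0<\delta_d<1$ such that $\sum_{n\in J}\mu(n)e(\phi(n))\ll N^{1-\delta_d}$, uniformly over intervals $J\subset(N,2N]$ and real polynomials $\phi$ of degree at most $d$.
\end{lemma}

\begin{proof}
Baker and Harman \cite{BH} proved the case $d=1$ under the hypothesis that, for some $a<1$, no Dirichlet $L$-function vanishes in $\Re s>a$. By \cite{O}, this holds with $a=7/8$.

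Let $d\ge2$, and let $\beta$ be the coefficient of $n^d$ in $\phi$. Suppose that the sum exceeds $N^{1-\delta}$, where $\delta$ is small. By Vaughan's identity, one of the averages in (2.2), with $G=e(\phi)$ and a suitable interval, exceeds $N_1N^{-C\delta}$. The coefficient of $n^d$ in its phase is $\beta l_1^d$ or $\beta(l_1^d-l_2^d)$. Apply (1.1), and argue as after (2.12). This gives $1\le q\le N^{C\delta}$ with $\|q\beta\|\le N^{C\delta-d}$.

So on $J$, $e(\beta n^d)$ is the product of a $q$-periodic sequence and a sequence of variation $O(N^{C\delta})$. Expand the first in linear phases, and remove the second by partial summation. By induction our sum is $O(N^{1-\delta_{d-1}+C\delta})$, a contradiction for small $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem 1]
Constants $f$ are covered by Lemma 7. Under (0.3) we have $R(mW)^\ell=N^{o(1)}$. By the reduction in \S0 and dyadic summation, it suffices to prove that
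\[
\sum_{n\in J}\mu(n)g(\psi(n))e(\phi(n))\ll N^{1-2\delta} \tag{2.15}
\]
for \emph{every} digital $g$, with $\psi$ and $\phi$ as in Theorem 6.

Put $\eta=\delta_d/2$. Merge the digits into consecutive groups of $L$, where $L=L(d)$ is large and the last group may be shorter. The function $g$ is digital in the new base, to which $w_j,Q_j,g_j,\Delta_j$ now refer. Let $W_1=(\sup_nw_n)^L$, formed with the original parameters, so that all the new bases are at most $W_1$. Put
\[
\hat g_j(\theta)=\frac1{w_j}\sum_{k<w_j}g_j(k)e(-k\theta),\qquad\mathcal N_j=\sup_\theta\sum_{a\bmod w_j}|\hat g_j(\theta+a/w_j)| .
\]
Then $\hat g(\xi)=\prod_j\hat g_j(Q_j\xi)$. Summing first over cosets of $w_0^{-1}\Z/\Z$, and so on, we get
\[
\sum_{\xi\in Q^{-1}\Z/\Z}|\hat g(\xi)|\le\prod_j\mathcal N_j. \tag{2.16}
\]
By Parseval's identity, $\mathcal N_j\le w_j^{1/2}$.

Suppose that $\Delta_j\le w_j^{-3}$. For a suitable $\zeta$ of modulus one,
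\[
\sum_{k\le w_j-2}\big|g_j(k+1)\overline{g_j(k)}-\zeta\big|^2=2(w_j-1)\Delta_j .
\]
By the Cauchy--Schwarz inequality, $g_j(k)=g_j(0)\zeta^k+O(w_j^{-1/2})$, and hence $\mathcal N_j\ll\log w_j$. For a full group and large $L$, this gives $\mathcal N_j\le w_j^{\eta/(4d)}$.

If the product of the $w_j$ with $\Delta_j>w_j^{-3}$ is at least $N^\eta$, then (2.15) follows from Theorem 6 with $\rho=W_1^{-4}$. Otherwise (2.16) is $\ll N^{\eta/2}Q^{\eta/(4d)}\le N^\eta$. Expanding $g$ and using Lemmas 5 and 7, we then bound the sum in (2.15) by $O(N^{1-\delta_d/2}\log N)$.
\end{proof}

\head{(3). Further Comments and an Application to Prime Times}

\noindent{\bf (1).} One often allows a final run $1^{a_{n,w_n}}$ in (0.2), as in \cite{ALR}. Deleting the terminal runs of ones from all the words gives the same subshift in the form (0.2), with $a_{n,i}$ replaced by $a_{n,i}+\sum_{j<n}a_{j,w_j}$. This preserves our growth conditions and (0.11). So Theorem 1 covers all bounded constructions in this wider sense. Likewise Theorem 8 covers the staircase, for which $w_n\sim n$ and the spacers at each stage are consecutive integers.

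\medskip\noindent{\bf (2).} Some restriction on $w_n$ is necessary. \emph{For each $d\ge2$ there is a system (0.2) with $a_{n,i}\in\{0,1\}$ and $w_n\ll h_n^{1/(d-1)}$ for which (0.1) fails with $P(n)=n^d$.}

Start with $B_1=010$. With spacers in $\{0,1\}$, no later word $B_nB_n$ contains $000$ or $111$. Given $B_n$, take $N\asymp h_n^{1/(d-1)}$ so large that consecutive $d$-th powers beyond $(N/2)^d$ differ by more than $10h_n$. Lay down copies of $B_n$ from left to right until the position $N^d$ is covered.

Between two consecutive $d$-th powers in this range, we can insert a total of $0$, $1$ or $2$ spacers at the first two junctions. This lets us choose the letter at the next power among three consecutive letters of $B_nB_n$, so both $0$ and $1$ are available. For $N/2<l\le N$, arrange that the letter at $l^d$ is $1$ exactly when $\mu(l)=1$. The resulting word is $B_{n+1}$, and $w_n\ll N^d/h_n\ll h_n^{1/(d-1)}$.

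The limit of the $B_n$ extends to a point $x\in X$. Along our sequence of $N$ we have $\sum_{N/2<l\le N}\mu(l)x_{l^d}\sim3N/(2\pi^2)$, so (0.1) fails.

\medskip\noindent{\bf (3).} By (2), no bound $w_n\le h_n^\varepsilon$ is enough to give (0.1) for all $P$. We do not know whether $w_n=h_n^{o(1)}$ suffices, or whether the spacer condition in (0.3) can be dropped. Nor do we prove the equidistribution in Theorem 8 for every weakly mixing bounded construction.

\medskip\noindent{\bf (4). Proof of Theorem 8.}
We may take $f$ as in (0.5), and we use the notation of \S0. Now $m\ll\log N$ and $R(mW)^\ell=(\log N)^{O(1)}$. Let $v$ be $1$, $\mu$ or $\Lambda$. We show that on each of the intervals $J$, uniformly in $x$,
\[
\sum_{n\in J}v(n)\Big(f(T^{P(n)}x)-\int f\,d\nu\Big)=o(N). \tag{3.1}
\]

Put $\delta=(\log N)^{-(1-\tau)/4}$. Take a smooth even function $0\le\varphi\le1$, supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. Split the integral in (0.8) with the weights $\varphi(\theta/\delta)$ and $1-\varphi(\theta/\delta)$.

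If $\|\theta\|\ge\delta$, then (0.10) and (0.11) give $\Delta_j\gg(\log N)^{-(1+\tau)/2}$ for all but boundedly many $j<m$. So (2.1) holds with $\eta=1/2$ and $\rho=(\log N)^{-(3+\tau)/4}$. Theorem 6 then saves a factor $\exp(-c(\log N)^{(1-\tau)/4})$, which beats every power of $\log N$. The second part of the integral thus contributes $o(N)$ to (3.1).

Since $F$ vanishes away from the zeros of $B_m$, the first part equals
\[
F^\sharp(t)=\sum_{t'=Z(k-R)}^{Z(k+R)}F(t')\,\delta\hat\varphi\big(\delta(t'-t)\big). \tag{3.2}
\]
This is bounded. The range of $t'$ contains $[t-R/2,t+R/2]$, and $\delta R\to\infty$.

Let $m_1=\lfloor(\log\log N)^2\rfloor$. Then $Q_{m_1}$ is $N^{o(1)}$ but exceeds every power of $\log N$. If $[k-R,k+R]$ contains a multiple of $Q_{m_1}$, then $\|\psi(n)/Q_{m_1}\|\le(R+1)/Q_{m_1}$. The leading coefficient of $\psi/Q_{m_1}$ has size $\asymp1/Q_{m_1}$. So by (1.2), this happens for at most $N(\log N)^{-2}$ values of $n$, and we may discard them.

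For the other $n$, the range of $t'$ lies in one copy of $B_{m_1}$. Fix $j$. A subword of $B_{m_1}$ of length $L\asymp\delta^{-1/2}$ consists of copies of $B_j$, at most two incomplete copies, and at most
\[
\sum_{j\le i<m_1}A_i\Big(\frac L{h_i}+2\Big)\le L\sum_{i\ge j}\frac{A_i}{h_i}+o(L)
\]
further spacers. Letting first $N$ and then $j$ tend to infinity, we see that the mean of $F$ over such a subword tends uniformly to $\int f\,d\nu$. The kernel in (3.2) varies on the longer scale $1/\delta$ and has total mass $1+o(1)$. Hence $F^\sharp(t)=\int f\,d\nu+o(1)$, which proves (3.1).

Recall that $f(T^{P(n)}x)=0$ on $J_0$. For $v=\mu$, (3.1) and the prime number theorem give (0.1), uniformly in $x$. If the runs of ones in $x$ satisfy the stated condition, then $|J_0|=o(N)$, because $|P'|\gg N^{d-1}$ on $(N,2N]$. In that case also $\sum_{n\in J_0}\Lambda(n)=o(N)$, and (3.1) for $v=1$ and $v=\Lambda$ gives the two limits. \qed

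\begin{thebibliography}{D-M-R-S}

\bibitem[Ad]{Ad} T.~Adams, \emph{Smorodinsky's conjecture on rank-one mixing}, Proc. Amer. Math. Soc. 126 (1998).

\bibitem[A-L-R]{ALR} E.~H.~El Abdalaoui, M.~Lema\'nczyk, T.~de la Rue, \emph{On spectral disjointness of powers for rank-one transformations and M\"obius orthogonality}, J. Funct. Anal. 266 (2014), 284--317.

\bibitem[B-H]{BH} R.~C.~Baker, G.~Harman, \emph{Exponential sums formed with the M\"obius function}, J. London Math. Soc. 43 (1991), 193--198.

\bibitem[B]{B} J.~Bourgain, \emph{On the correlation of the Moebius function with rank-one systems}, J. Anal. Math. 120 (2013), 105--130.

\bibitem[D-M-R]{DMR} M.~Drmota, C.~Mauduit, J.~Rivat, \emph{The sum-of-digits function of polynomial sequences}, J. London Math. Soc. 84 (2011).

\bibitem[D-M-R-S]{DMRS} M.~Drmota, C.~Mauduit, J.~Rivat, L.~Spiegelhofer, \emph{M\"obius orthogonality of sequences with maximal entropy}, arXiv:2001.07898.

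\bibitem[D-R]{DR} M.~Drmota, J.~Rivat, \emph{Digital functions along squares of prime numbers}, arXiv:2509.17474.

\bibitem[E]{E} T.~Eisner, \emph{A polynomial version of Sarnak's conjecture}, arXiv:1501.04323.

\bibitem[E-G]{EG} M.~Etedadialiabadi, S.~Gao, \emph{Sarnak's conjecture for rank-one subshifts}, arXiv:2109.01200.

\bibitem[G-T]{GT} B.~Green, T.~Tao, \emph{The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math. 175 (2012).

\bibitem[H]{H} J.~A.~Haight, \emph{Difference covers which have small $k$-sums for any $k$}, Mathematika 20 (1973).

\bibitem[I-K]{IK} H.~Iwaniec, E.~Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc., 2004.

\bibitem[Ko]{Ko} J.~Konieczny, \emph{Gowers norms for the Thue--Morse and Rudin--Shapiro sequences}, Ann. Inst. Fourier 69 (2019).

\bibitem[L-S]{LS} Z.~Lian, R.~Shi, \emph{A counter-example for polynomial version of Sarnak's conjecture}, Adv. Math. 384 (2021).

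\bibitem[M-R]{MR} C.~Mauduit, J.~Rivat, \emph{La somme des chiffres des carr\'es}, Acta Math. 203 (2009).

\bibitem[O]{O} OpenAI, \emph{The Quasi-Riemann Hypothesis: A Zero-Free Half-Plane $\Re s>7/8$}, preprint with Lean formalization, 30 September 2026, github.com/openai/math.

\bibitem[Ru]{Ru} I.~Z.~Ruzsa, \emph{More differences than multiple sums}, preprint, 2016.

\bibitem[Ry]{Ry} V.~V.~Ryzhikov, \emph{Bounded ergodic constructions, disjointness, and weak limits of powers}, Trans. Moscow Math. Soc. 74 (2013).

\bibitem[Sc]{Sc} W.~M.~Schmidt, \emph{Small Fractional Parts of Polynomials}, CBMS Regional Conf. Ser. 32, Amer. Math. Soc., 1977.

\bibitem[S1]{S1} L.~Spiegelhofer, \emph{The level of distribution of the Thue--Morse sequence}, Compos. Math. 156 (2020); arXiv:1803.01689.

\bibitem[S2]{S2} L.~Spiegelhofer, \emph{Thue--Morse along the sequence of cubes}, preprint, 2023.

\end{thebibliography}

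\end{document}
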